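\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Unbounded Harbourne constants]{Unbounded Harbourne constants of irreducible complex plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Finiteness of the Harbourne constant of the complex projective plane would imply the bounded negativity conjecture for all blow-ups of the plane at distinct points.
We shall prove that this constant is $-\infty$, even if only irreducible curves with ordinary singularities are allowed.
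It follows that the Harbourne constant of every smooth complex projective surface is $-\infty$.

We also show that self-intersection numbers of irreducible curves on blow-ups of the plane at $s$ points have no lower bound that is polynomial in $s$.
\end{abstract}

\section{Introduction}

How negative the self-intersection number of a curve can be is an old question in the theory of surfaces.
The bounded negativity conjecture says that, on a given smooth complex projective surface, these numbers are bounded below for reduced curves (see \cite{BHK}).

Blow-ups of $\bP^2$ are the first test case.
In order to treat all of them at once, Bauer, Di Rocco, Harbourne, Huizenga, Lundman, Pokora and Szemberg~\cite{BDH} introduced the numbers
\[
H(C,Z)=\frac{C^2-\sum_{p\in Z}m_p(C)^2}{{}^\#Z},\qquad H(X)=\inf_{C,Z}H(C,Z).
\]
Here $C$ is a reduced curve on a smooth projective surface $X$, $Z$ is a non-empty finite subset of $X$, and $m_p(C)$ is the multiplicity of $C$ at $p$.
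The numerator is the self-intersection number of the proper transform of $C$ on the blow-up at $Z$.
One calls $H(X)$ the Harbourne constant of $X$.
For a singular curve we write $H(C)=H(C,\Sing C)$.
If $H(\bP^2)$ were finite, the conjecture would hold on every blow-up of $\bP^2$ at $s$ distinct points, with a bound linear in $s$.
So the basic problem on these constants is whether $H(\bP^2)$ is finite.

The evidence over $\bC$ has pointed to the value $-4$.
Arrangements of lines satisfy $H(C)\ge -4$, and Wiman's arrangement has $H(C)=-225/67$ \cite{BDH}.
Roulleau~\cite{Rou} found unions of cubics with $H(C)$ tending to $-4$.
Pokora and Ro\'e~\cite{PR} used ramified coverings to approach $-25/7$ by curves with ordinary singularities.
Among irreducible curves, nodal rational curves approach $-2$ from above.
We are not aware of smaller values in the literature.
Harbourne~\cite{Har} asks whether $H(\bP^2)=-4$, and whether any irreducible plane curve satisfies $H(C)\le -2$.

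The aim of this paper is to answer these questions.
We start from the point of view of Kurano~\cite{Kur}, who studies a curve on the blow-up of a toric surface at $(1,1)$ through its equation $\varphi(v,w)$ in the torus.
If $\varphi$ has Newton polygon $P_\varphi$ and multiplicity $r$ at $(1,1)$, the self-intersection number is $2|P_\varphi|-r^2$.
Passing to $\varphi(v^n,w^n)$ multiplies both this number and the number of blown-up points by $n^2$.
A point on the toric boundary, however, has only $n$ preimages.
We exploit this difference by choosing $\varphi$ with many contacts of order $n$ with the boundary.
Such equations are obtained from Belyi functions.

Power maps were applied to negative curves by Cutkosky and Kurano~\cite{CK}, and to Harbourne constants in \cite{PR}.
The closest earlier construction is the counterexample to bounded negativity in positive characteristic due to Cheng and van Dobben de Bruyn~\cite{CD}.
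Our Belyi functions take the place that the Frobenius map has there (Remark~\ref{frob}).

To measure the negativity that $s$ points can produce, put
\[
b(s)=\sup\Bigl(\sum_{p\in Z}m_p(C)^2-(\deg C)^2\Bigr)\le\infty ,
\]
where $C$ runs over irreducible plane curves and $Z$ over sets of at most $s$ distinct points of $\bP^2$.
Our main result is as follows.

\begin{Theorem}\label{main}
Let the base field be $\bC$.
\begin{itemize}
\item[(a)]
Let $n\ge5$ be odd.
Let $N$ be a term of the sequence defined by $N_0=3$, $N_{j+1}=nN_j+2$, and put $d=N(n-1)/2$.
There exists an irreducible plane curve $C$ of degree $nd$ whose singularities consist of $n^2$ ordinary points of multiplicity $d-1$ and $nN$ ordinary points of multiplicity $n$.
It satisfies
\[
H(C)=-\frac{n(N+1)}{n+N}.
\]
In particular, $H(C)$ is not bounded below for irreducible plane curves with ordinary singularities.
\item[(b)]
Every smooth projective surface $X$ satisfies $H(X)=-\infty$.
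\item[(c)]
For all sufficiently large $s$ we have
\[
b(s)\ \ge\ s^{\frac{\log s}{5\log\log s}} .
\]
\end{itemize}
\end{Theorem}

The proof is given in Section~\ref{sect4}.
The two smallest cases of (a) with $n=5$ are a curve of degree $30$ with $H(C)=-5/2$ and a curve of degree $170$ with $H(C)=-45/11<-4$ (Example~\ref{small}).
The theorem does not decide the bounded negativity conjecture itself, because the number of points grows with the curve (Remark~\ref{limit}).

\section{Preliminaries}

All varieties are defined over $\bC$.
Let $(x_0:x_1:x_2)$ be coordinates of $\bP^2$, and put $v=x_0/x_2$, $w=x_1/x_2$.
Let $T=\Spec\bC[v^{\pm1},w^{\pm1}]$ be the torus and $e=(1,1)$ its identity.
For a Laurent polynomial $\varphi$, we denote its Newton polygon by $P_\varphi$ and the area of that polygon by $|P_\varphi|$.
A singular point of multiplicity $r$ is \emph{ordinary} if it has $r$ distinct tangent directions.

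\begin{Remark}
Let $C\subset\bP^2$ be an irreducible curve of degree $d$ that contains no vertex of the coordinate triangle, and let $\varphi$ be its equation in $T$.
Then $P_\varphi$ is the triangle with vertices $(0,0)$, $(d,0)$, $(0,d)$, and $2|P_\varphi|=d^2$.
Suppose that $C$ has multiplicity $r$ at $e$.
In \cite[Definition~3.1]{Kur}, $\varphi$ is called an $r$-nct when $2|P_\varphi|-r^2<0$.
For our equations this number will be positive.
The next lemma shows how contacts with the boundary make up for it.
\end{Remark}

\begin{Lemma}\label{power}
Let $n\ge2$.
Let $C\subset\bP^2$ be an irreducible curve of degree $d$ that contains no vertex of the coordinate triangle, with equation $\varphi$ in $T$.
Assume the following:
\begin{enumerate}
\item $C$ has an ordinary point of multiplicity $r\ge2$ at $e$ and is smooth elsewhere.
\item Every local intersection number of $C$ with a coordinate line is $1$ or $n$. The value $n$ occurs at exactly $N$ points.
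\item The value $1$ occurs both on $x_0=0$ and on $x_1=0$.
\end{enumerate}
Then $\varphi(v^n,w^n)$ defines an irreducible plane curve $C_n$ of degree $nd$.
Its singularities are $n^2$ ordinary points of multiplicity $r$ and $nN$ ordinary points of multiplicity $n$, and
\begin{equation}\label{Hformula}
H(C_n)=\frac{n\,(2|P_\varphi|-r^2-nN)}{n+N}.
\end{equation}
\end{Lemma}

\begin{proof}
The curve $C_n$ is the pull-back of $C$ by $\nu:(x_0:x_1:x_2)\mapsto(x_0^n:x_1^n:x_2^n)$.
Over $T$, the map $\nu$ is an \'etale Galois covering with group $\mu_n\times\mu_n$.
Hence $C_n\cap T$ has $n^2$ ordinary points of multiplicity $r$ and is smooth elsewhere.

Let $p\in C$ lie on a coordinate line, say on $v=0$, and put $\eta=w-w(p)$.
The point $p$ has $n$ preimages.
At each of them $\nu$ has the form $(u,\eta)\mapsto(u^n,\eta)$ in local analytic coordinates.
If the intersection number at $p$ is $1$, then $C$ is given by $\eta=\psi(v)$ for a holomorphic function $\psi$, and $\eta=\psi(u^n)$ is smooth.
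If it is $n$, then $C$ is given by $v=\eta^n\psi(\eta)$ with $\psi(0)\ne0$.
In that case $u^n=\eta^n\psi(\eta)$ is an ordinary point of multiplicity $n$.

No component of $C_n$ is a coordinate line.
So $C_n$ is irreducible if the covering $\nu$ is connected over the smooth curve $(C\cap T)\setminus\{e\}$.
By (3), there is a point of $C$ where $v$ has a simple zero and $w$ is a unit.
A small loop around it has monodromy $(\zeta,1)$, where $\zeta$ is a primitive $n$th root of unity.
In the same way $(1,\zeta)$ occurs.
Thus the monodromy group is $\mu_n\times\mu_n$, and the covering is connected.

Finally we have
\[
H(C_n)=\frac{n^2d^2-n^2r^2-nN\cdot n^2}{n^2+nN},
\]
which is (\ref{Hformula}).
\end{proof}

We shall use one classical result from complex dynamics.

\begin{Theorem}[{\cite[Corollary~14.5]{Mil}}]\label{pcf}
Let $f:\bP^1\to\bP^1$ have degree at least $2$.
Assume that every critical point of $f$ has a finite forward orbit.
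Then the multiplier of each fixed point of $f$ is either $0$ or of absolute value greater than $1$.
\end{Theorem}

The next two lemmas are standard, and are needed only for Theorem~\ref{main} (c).
The first one removes infinitely near points.

\begin{Lemma}\label{distinct}
Let $S$ be obtained from $\bP^2$ by $s$ successive blow-ups at points.
Then there is a birational morphism $S'\to S$, where $S'$ is the blow-up of $\bP^2$ at no more than $3s$ distinct points.
If $S$ contains an irreducible curve $C$ with $C^2\le-2$, then $b(3s)\ge -C^2$.
\end{Lemma}

\begin{proof}
We use induction on $s$.
Let $S$ be the blow-up of $S_1$ at $p'$, and let $S_1'\to S_1$ be given by induction, where $S_1'$ is the blow-up of $\bP^2$ at a set $Z_1$.
If $S_1'\to S_1$ is not an isomorphism over $p'$, it factors through $S$ by \cite[V, Proposition~5.3]{Hart}.
Otherwise we regard $p'$ as a point of $S_1'$.
If it lies on no exceptional curve of $S_1'\to\bP^2$, we simply add it to $Z_1$.

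Suppose that $p'$ lies on the exceptional curve over $p\in Z_1$.
Take general points $o_1,o_2\in\bP^2$.
On the blow-up of $\bP^2$ at $p,o_1,o_2$, the proper transforms of the three lines joining these points contain neither $p'$ nor a point of $Z_1\setminus\{p\}$.
Contracting these three curves gives $\bP^2$ again.
Hence the blow-up of $S_1'$ at $p',o_1,o_2$ is a blow-up of $\bP^2$ at ${}^\#Z_1+3$ distinct points, and it maps to $S$.

The proper transform of $C$ on $S'$ has self-intersection number at most $C^2\le-2$.
So it is not an exceptional curve of $S'\to\bP^2$, and the last assertion follows.
\end{proof}

We say that a rational function on a smooth surface is \emph{resolved} by a sequence of blow-ups at points if it becomes a morphism to $\bP^1$.
If two functions are resolved by $i$ and $j$ blow-ups respectively, then at most $i+j$ blow-ups resolve both.
Let $F_0=0$, $F_1=F_2=1$, $F_3=2,\ldots$ be the Fibonacci numbers.

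\begin{Lemma}\label{fib}
Let $q\ge7$ satisfy $q\equiv1\pmod 6$, and put $n=F_qF_{q+1}$, $k=F_q^2$.
Then $n$ is odd.
If $(\tau,u)$ are local coordinates at a point of a smooth surface, then at most $2q$ blow-ups over that point resolve both $\tau^k/u^n$ and $\tau^{k-1}/u^n$ near it.
\end{Lemma}

\begin{proof}
The number $F_j$ is even only if $3$ divides $j$, so $n$ is odd.
Since $q$ is odd, Cassini's identity gives $k-1=F_{q-1}F_{q+1}$.
Therefore
\[
\tau^k/u^n=(\tau^{F_q}/u^{F_{q+1}})^{F_q},\qquad
\tau^{k-1}/u^n=(\tau^{F_{q-1}}/u^{F_q})^{F_{q+1}} .
\]
One blow-up resolves $\tau/u$.
For $j\ge2$, after one blow-up the function $\tau^{F_j}/u^{F_{j+1}}$ has a single point of indeterminacy.
There it equals $\tau_1^{F_j}/u^{F_{j-1}}$, where $\tau_1=\tau/u$.
By induction, $j$ blow-ups resolve $\tau^{F_j}/u^{F_{j+1}}$.
\end{proof}

\section{Definition of $n$-uniform functions and basic properties}

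This section provides the curves to which Lemma~\ref{power} will be applied.
Let $t$ be the coordinate of $\bP^1$.
We fix linear forms $\ell_0,\ell_1,\ell_2$ on $\bP^1$ with $t=\ell_0/\ell_2$ and $\ell_0+\ell_1=\ell_2$.
They vanish at $0,1,\infty$ respectively.

\begin{Definition}
Let $n\ge2$.
A map $f:\bP^1\to\bP^1$ of degree at least $2$ is called \emph{$n$-uniform} if the following hold:
\begin{enumerate}
\item Every critical point of $f$ has ramification index $n$ and is mapped into $\{0,1,\infty\}$.
\item Each of $f^{-1}(0)$, $f^{-1}(1)$, $f^{-1}(\infty)$ contains at least two non-critical points.
\end{enumerate}
We denote the number of critical points by $N(f)$.
We say that $f$ is \emph{normalized} if $0,1,\infty$ are non-critical fixed points of $f$.
\end{Definition}

Any $n$-uniform function can be normalized by a M\"obius transformation of the source.
By the Riemann--Hurwitz formula,
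\begin{equation}\label{RH}
\deg f=d+1,\qquad\text{where}\quad 2d=N(f)(n-1).
\end{equation}

\begin{Example}\label{five}
We have the identity
\[
t^5(2t^2-7t+7)+(1-t)^5(2t^2+3t+2)=7t^2-7t+2 .
\]
Hence $f=t^5(2t^2-7t+7)/(7t^2-7t+2)$ has ramification index $5$ at each of $0,1,\infty$.
Its degree is $7$, so it has no other critical point.
It is $5$-uniform with $N(f)=3$.
\end{Example}

\begin{Proposition}\label{exist}
Let $n\ge5$ be odd.
\begin{enumerate}
\item There exists an $n$-uniform function $f$ with $N(f)=3$.
\item If $f$ is $n$-uniform, there exists an $n$-uniform function $\tilde f$ with $N(\tilde f)=nN(f)+2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We shall prove (1) by the classical method of Pad\'e approximation.
Write $n=2m+1$.
Consider the equation
\[
\ell_0^nQ_0+\ell_1^nQ_1=\ell_2^nQ_2
\]
for binary forms $Q_0,Q_1,Q_2$ of degree $m$.
It consists of $3m+2$ linear equations in $3m+3$ unknowns, so it has a non-zero solution.
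Since $m<n$, no $\ell_i^n$ divides a non-zero form of degree $m$.
It follows that all $Q_i$ are non-zero and that $f=\ell_0^nQ_0/\ell_2^nQ_2$ is not constant.

Let $\delta$ be the degree of the greatest common divisor of the three terms of the equation, and let $\delta_i\le m$ be the exponent of $\ell_i$ in that divisor.
Then $\deg f=3m+1-\delta$.
Moreover $f$ fixes $0,1,\infty$, with ramification indices at least $n-\delta_0$, $n-\delta_1$, $n-\delta_2$.
The Riemann--Hurwitz formula gives
\[
6m-2\delta\ \ge\ \sum_{i=0}^2(n-\delta_i-1)\ \ge\ 6m-\delta .
\]
Thus $\delta=0$, the three indices are equal to $n$, and there is no other critical point.
Each of the three fibers contains $3m+1-n=m\ge2$ non-critical points.

Next we shall prove (2).
Choose a M\"obius transformation $\mu$ such that $\mu(0)$ and $\mu(\infty)$ are non-critical points in $f^{-1}(0)$ and $f^{-1}(1)$ respectively.
Put $\tilde f(t)=f(\mu(t^n))$.
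Its critical points are $0$, $\infty$ and the $n$ preimages of each critical point of $f$.
All of them have index $n$ and are mapped into $\{0,1,\infty\}$.
Each of the three fibers of $f$ contains a non-critical point other than $\mu(0)$ and $\mu(\infty)$.
It gives $n$ non-critical points in the corresponding fiber of $\tilde f$.
\end{proof}

\begin{Proposition}\label{curve}
Let $f$ be a normalized $n$-uniform function of degree $d+1$, where $d\ge3$.
Let $C_f\subset\bP^2$ be the curve parametrized by
\begin{equation}\label{param}
v=\frac{f(t)}{t},\qquad w=\frac{1-f(t)}{1-t}.
\end{equation}
Then $C_f$ has degree $d$ and satisfies the assumptions of Lemma~\ref{power} with $r=d-1$ and $N=N(f)$.
\end{Proposition}

\begin{proof}
Write $f=A_0/A_2$ with coprime forms of degree $d+1$, and put $A_1=A_2-A_0$.
Since $f$ fixes $0,1,\infty$, we can write $A_i=\ell_iB_i$.
The forms $B_0,B_1,B_2$ have degree $d$ and are pairwise coprime.
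The map (\ref{param}) is $(B_0:B_1:B_2)$, so $C_f$ contains no vertex of the triangle.

From $\ell_0B_0+\ell_1B_1=(\ell_0+\ell_1)B_2$ we obtain a non-zero form $G$ of degree $d-1$ with
\begin{equation}\label{G}
B_0-B_2=\ell_1G,\qquad B_1-B_2=-\ell_0G .
\end{equation}
Let $Y_e$ be the blow-up of $\bP^2$ at $e$, with exceptional curve $E$.
By (\ref{G}), the parametrization lifts to a section of the projection $Y_e\to\bP^1$ from $e$, and $E$ cuts out the divisor of $G$ on this section.
Hence $C_f$ has degree $d$ and multiplicity $d-1$ at $e$.
Away from $e$, the parametrization is an isomorphism onto $C_f$.

The fixed points of $f$ are the zeros of
\[
\ell_2A_0-\ell_0A_2=\ell_0\ell_1\ell_2G ,
\]
and a multiple zero is a fixed point with multiplier $1$.
The critical values of $f$ are fixed by $f$, so Theorem~\ref{pcf} applies.
Therefore $G$ has $d-1$ distinct zeros, and $e$ is an ordinary point of $C_f$.

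The zeros of $B_0$ are the points of $f^{-1}(0)\setminus\{0\}$, and their multiplicities are the ramification indices of $f$.
The same holds for $B_1$ and $B_2$ with the fibers over $1$ and $\infty$.
This gives (2) of Lemma~\ref{power}.
Each fiber contains a non-critical point besides the fixed one, which gives (3).
\end{proof}

\section{The Harbourne constant of the plane and the growth of $b(s)$}\label{sect4}

Parts (a) and (b) of Theorem~\ref{main} follow quickly from the previous sections.
For (c) we need a form of the construction that can be applied to an arbitrary negative curve, so that it can be repeated.
We replace the power map by a cyclic covering of the torus, for which a boundary point has just one preimage.
The role of the Belyi function is taken over by three sections of a ruled surface that meet each other only with high order of contact.
The following lemma lets us place points of contact at prescribed positions.

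\begin{Lemma}\label{interp}
Let $k\ge1$, and let $t_j,\alpha_j,\gamma_j$ $(1\le j\le\sigma)$ be $3\sigma$ distinct complex numbers.
There is a neighborhood $U$ of $0$ in $\bC^\sigma$ such that, for every $(y_1,\ldots,y_\sigma)\in U$, there exist $h,g_0,g_1\in\bC(t)$ with the following properties:
\begin{enumerate}
\item $h^k=g_0-g_1$.
\item $h$ has at most $4\sigma$ zeros and poles in total. They are simple and different from $\infty$. Each $t_j$ is a zero.
\item The poles of $g_0$ lie among the $\alpha_j$, the poles of $g_1$ are exactly the $\gamma_j$, and $g_0(\infty)=0$.
\item $g_0(t_j)=y_j$ for all $j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For small $\varepsilon=(\varepsilon_1,\ldots,\varepsilon_\sigma)\in\bC^\sigma$, put
\[
h_0=\prod_j\frac{t-t_j}{t-\gamma_j},\qquad
h=h_0\prod_j\Bigl(1+\frac{\varepsilon_j}{t-\alpha_j}\Bigr).
\]
Let $g_0$ be the sum of the principal parts of $h^k$ at $\alpha_1,\ldots,\alpha_\sigma$, and put $g_1=g_0-h^k$.
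Then (1), (2), (3) hold.
The map $\Phi(\varepsilon)=(g_0(t_1),\ldots,g_0(t_\sigma))$ is polynomial, and
\[
g_0(t_i)=\sum_j\frac{k\,h_0(\alpha_j)^k}{t_i-\alpha_j}\,\varepsilon_j+(\text{terms of degree at least $2$ in }\varepsilon).
\]
We have $h_0(\alpha_j)\ne0$, and the Cauchy matrix $\bigl(1/(t_i-\alpha_j)\bigr)$ is invertible.
By the inverse function theorem, $\Phi$ maps every neighborhood of $0$ onto a set containing a neighborhood of $0$.
\end{proof}

\begin{Proposition}\label{amplify}
Let $q\ge7$ satisfy $q\equiv1\pmod6$, and put $n=F_qF_{q+1}$.
Then, for every $s\ge3$,
\[
b\bigl(24n+24q(s+1)+3\bigr)\ \ge\ n\,b(s).
\]
\end{Proposition}

\begin{proof}
A line through three points shows that $b(s)\ge2$.
Take an irreducible curve with self-intersection number $-\beta\le-2$ on a blow-up of $\bP^2$ at no more than $s$ distinct points.
It is enough to show that the left-hand side is at least $n\beta$.
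Put $k=F_q^2$.

\smallskip
\emph{Step 1. A ruled model.}
Blow up two further general points $o_1,o_2$, and call the resulting surface $S$.
The projections from $o_1$ and $o_2$ exhibit $S$ as the blow-up of $\bP^1\times\bP^1$ at $\sigma\le s+1$ points that lie on distinct fibers of the first projection.
One of them is the image of the line $o_1o_2$.
Let $C\subset S$ be the proper transform of our curve, so that $C^2=-\beta$.
Choose coordinates $(t,y)$ on $\bP^1\times\bP^1$ in which these points are $(t_j,y_j)\in\bC^2$, with $y_1\ne0$.

The components of fibers of $t$ have self-intersection number $0$ or $-1$, and the curve $y=\infty$ has self-intersection number $0$.
So $C$ is none of these curves.
Choose $\alpha_j,\gamma_j$ as in Lemma~\ref{interp} in such a way that $C$ contains none of the points $(\alpha_j,\infty)$, $(\gamma_j,\infty)$.
After multiplying $y$ by a small constant, we may assume that $(y_1,\ldots,y_\sigma)\in U$.
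Take $h,g_0,g_1$ as in that lemma, and define a rational function $f$ on $S$ by
\begin{equation}\label{yf}
y=g_0-fh^k=g_1+(1-f)h^k .
\end{equation}
Let $\Lambda$ be the set of zeros and poles of $h$.
The poles of $g_0$ and $g_1$ lie in $\Lambda$, and so do the $t_j$.
Hence $(t,f)$ identifies the part of $S$ over $\bP^1\setminus\Lambda$ with $(\bP^1\setminus\Lambda)\times\bP^1$.

The sections $f=0,1,\infty$ are the curves $y=g_0$, $y=g_1$, $y=\infty$.
The function $g_0$ is not constant, since $g_0(t_1)\ne0=g_0(\infty)$.
So the first section contains some $(\alpha_j,\infty)$.
The second contains $(\gamma_1,\infty)$.
Therefore $C$ is none of the three sections.

\smallskip
\emph{Step 2. A cyclic covering of the torus.}
Let $\theta$ be a M\"obius transform of $t$, to be chosen below.
As in (\ref{param}), put
\[
v=\frac f\theta,\qquad w=\frac{1-f}{1-\theta}.
\]
Then $\theta=(1-w)/(v-w)$ and $f=v\theta$, so $\bC(S)=\bC(v,w)$.
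Adjoin an element $z$ with $z^n=vw$.
The resulting field is $L=\bC(v,z)$, and it has degree $n$ over $\bC(S)$.
In $L$ we have
\[
\theta=\frac{v-z^n}{v^2-z^n},\qquad f=\frac{v(v-z^n)}{v^2-z^n}.
\]
On $\bP^1\times\bP^1$ with coordinates $(v,z)$, each of these is a ratio of two forms of bidegree $(2,n)$.
This class has self-intersection number $4n$.
Each blow-up of a base point lowers the self-intersection number of the moving part of a pencil by at least one.
So at most $8n$ blow-ups resolve both functions.
We obtain a smooth surface $W$ and a morphism
\[
\pi=(\theta,f):W\longrightarrow\bP^1\times\bP^1
\]
of degree $n$.
The pair $(W,\pi)$ depends only on $n$.

There is a finite set $\Theta\supset\{0,1,\infty\}$ such that $\pi$ is finite over $(\bP^1\setminus\Theta)\times\bP^1$.
There $W$ is the normalization of the covering
\[
z^n=\frac{f(1-f)}{\theta(1-\theta)} .
\]
Since $n$ is odd, this covering is totally ramified along $f=0,1,\infty$.
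Thus, for $\theta_0\notin\Theta$, each of the points $(\theta_0,0)$, $(\theta_0,1)$, $(\theta_0,\infty)$ has a single preimage.
At that preimage there are local analytic coordinates $(\tau,u)$ such that $\tau$ is a local parameter of the base, and $u^n$ equals $f$, $1-f$ or $1/f$ respectively.

We now choose $\theta$ general.
Then $\theta(\Lambda)\cap\Theta=\emptyset$.
Moreover, the fiber $\theta=0$ meets $C$ transversally at a smooth point $p$ with $f(p)\notin\{0,1,\infty\}$.

\smallskip
\emph{Step 3. Resolution of the rational map $W\dashrightarrow S$.}
By Step 1, this map is a morphism over $\bP^1\setminus\Lambda$.
Let $\lambda\in\Lambda$ and put $\tau=t-\lambda$.
Near the fiber over $\lambda$, it is enough to resolve $y$ if $\lambda$ is none of the $t_j$.
If $\lambda=t_j$, it is enough to resolve $y$ and $(y-y_j)/\tau$, because near this fiber $S$ is the closure of the graph of the latter function.
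We use (\ref{yf}) and distinguish three cases.

Suppose that $\lambda$ is a zero of $h$.
Then $g_0$ is regular at $\lambda$.
On the fiber over $\lambda$, the function $fh^k$ is regular except at the point where $f=\infty$.
There it is a unit times $\tau^k/u^n$.
If $\lambda=t_j$, we also have
\[
\frac{y-y_j}{\tau}=\frac{g_0-y_j}{\tau}-\frac{fh^k}{\tau}.
\]
The first term is regular by Lemma~\ref{interp} (4).
The second is regular except at the same point, where it is a unit times $\tau^{k-1}/u^n$.

Suppose that $\lambda=\gamma_j$.
Then $g_0$ is regular at $\lambda$.
The only point of indeterminacy of $fh^k$ on the fiber is the point where $f=0$.
There $fh^k$ is a unit times $u^n/\tau^k$.

Suppose that $\lambda=\alpha_j$.
Then $g_1$ is regular at $\lambda$, and the same argument applies to $(1-f)h^k$ at the point where $f=1$.

In every case at most $2q$ blow-ups are needed, by Lemma~\ref{fib}.
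Since ${}^\#\Lambda\le4\sigma$, we obtain a morphism $\psi:Y\to S$ of degree $n$, where $Y$ comes from $\bP^1\times\bP^1$ by at least one and at most $8n+8q\sigma$ blow-ups.
Hence $Y$ comes from $\bP^2$ by at most $8n+8q(s+1)+1$ blow-ups.

\smallskip
\emph{Step 4. The curve.}
The function $vw$ is a unit at the generic point of $C$.
Its restriction to $C$ has a simple pole at $p$.
So $z^n-vw$ is irreducible over $\bC(C)$.
Consequently exactly one irreducible curve $C'\subset Y$ dominates $C$, and $\psi$ is unramified at its generic point.
Write $\psi^*C=C'+R$, where $R$ is supported on curves contracted by $\psi$.
Then $\psi^*C\cdot R=0$, and $R^2\le0$ by the Hodge index theorem.
Therefore
\[
(C')^2=(\psi^*C)^2+R^2\le nC^2=-n\beta .
\]
Applying Lemma~\ref{distinct} to $Y$ and $C'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
First we shall prove (a).
By Proposition~\ref{exist}, there is a normalized $n$-uniform function $f$ with $N(f)=N$.
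Its degree is $d+1$ by (\ref{RH}), and $d\ge6$.
By Proposition~\ref{curve}, we can apply Lemma~\ref{power} to $C_f$ with $r=d-1$.
We obtain an irreducible curve $C$ with the stated degree and singularities.
Since $2d=N(n-1)$, we have
\[
2|P_\varphi|-r^2-nN=2d-1-nN=-(N+1).
\]
Now (\ref{Hformula}) gives the value of $H(C)$.
For $N=3n+2$ this value is $-3n(n+1)/(4n+2)$, which tends to $-\infty$ as $n$ grows.

Next we shall prove (b).
Choose a finite surjective morphism $\rho:X\to\bP^2$, and let $\delta$ be its degree.
Let $C$ be a curve as in (a).
After a general projective transformation, no singular point of $C$ lies on the branch locus of $\rho$.
In particular, $C$ is not contained in that locus.
Then $\rho^*C$ is reduced and $(\rho^*C)^2=\delta C^2$.
Each singular point of $C$ has $\delta$ preimages, at which $\rho^*C$ has the same multiplicity.
Hence $H(\rho^*C,\rho^{-1}(\Sing C))=H(C)$, and (b) follows from (a).

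Finally we shall prove (c).
For $s\ge3$, take the least $q\ge7$ with $q\equiv1\pmod6$ and $F_qF_{q+1}\ge s$.
The numbers $F_qF_{q+1}$ grow geometrically in $q$, so $F_qF_{q+1}=O(s)$ and $q=O(\log s)$.
The function $b$ is non-decreasing.
Thus Proposition~\ref{amplify} gives an absolute constant $K\ge2$ such that
\begin{equation}\label{rec}
b(s')\ge s\,b(s)\qquad\text{whenever } s\ge3 \text{ and } s'\ge Ks\log s .
\end{equation}
Now let $s$ be large.
Put $M=\lceil K\log s\rceil$ and $s_i=\lceil\sqrt s\,\rceil M^i$, and let $j$ be the largest integer with $s_j\le s$.
For $i<j$, (\ref{rec}) gives $b(s_{i+1})\ge\sqrt s\;b(s_i)$.
Hence $b(s)\ge s^{j/2}$.
Since
\[
j=(1+o(1))\frac{\log s}{2\log\log s},
\]
we obtain (c).
\end{proof}

\begin{Example}\label{small}
Normalize the function of Example~\ref{five}.
Then $n=5$, $N=3$ and $d=6$.
We obtain an irreducible curve of degree $30$ with exactly $25+15=40$ singular points, all ordinary of multiplicity $5$.
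Its geometric genus is $406-400=6$, and
\[
H(C)=\frac{900-40\cdot25}{40}=-\frac52 .
\]
The next case is $N=17$, $d=34$.
The curve has degree $170$, with $25$ ordinary points of multiplicity $33$ and $85$ ordinary points of multiplicity $5$.
Here
\[
H(C)=\frac{28900-27225-2125}{110}=-\frac{45}{11}.
\]
For fixed $n$, the values in Theorem~\ref{main} (a) tend to $-n$ as $N$ grows.
\end{Example}

\begin{Remark}\label{frob}
The coordinates in (\ref{param}) go back to the relation between products of Fermat curves and Fermat surfaces found by Shioda and Katsura~\cite{SK}.
In characteristic $p$, the choice $f=t^{p^a}$ turns (\ref{param}) into $(t^{p^a-1},(1-t)^{p^a-1})$.
Up to signs, the curves of \cite{CD} are components of the pull-back of this curve by the $n$th power map, where $n$ divides $p^a-1$.
For $n>3$ their negativity is unbounded already on the blow-up at the $n^2$ preimages of $e$, which is a fixed surface.
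In characteristic $0$ the Riemann--Hurwitz formula forces the ramification of $f$ to be spread over many points, and we have to blow up the resulting points of the triangle as well.
\end{Remark}

\begin{Remark}\label{limit}
Theorem~\ref{main} (c) shows that a bound depending only on the number $s$ of blown-up points, if one exists, must grow faster than every power of $s$.
We do not know whether $b(s)$ is finite for every $s$.
Our argument cannot show that it is infinite, because each use of Proposition~\ref{amplify} adds a number of points that is at least of the order of the degree $n$ of the covering.
\end{Remark}

\end{document}
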